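\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathbb K}
\newcommand{\G}{\mathsf G}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\av}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Toeplitz determinants and the Ising model]{Toeplitz determinants and the Ising model on periodic planar graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the spontaneous magnetization of the Ising ferromagnet on any periodic planar graph is an algebraic function of the Boltzmann weights, and that it vanishes at the critical point with exponent $1/8$. Along every lattice direction the two-point function has the same Fisher-Hartwig and Painlev\'e III asymptotics as on the square lattice.
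\end{abstract}

\maketitle

Let $f(z)$ be a bounded $d\times d$ matrix function on the unit circle, with Fourier coefficients $f_j$, $j\in\Z$. Put
\[
T_n(f)=(f_{j-l})_{j,l=0}^{n-1},\qquad T(f)=(f_{j-l})_{j,l=0}^\infty,\qquad D_n(f)=\det T_n(f).
\]
If $f$ is smooth and $\det f$ is a nonzero constant, the Szeg\H o-Widom theorem \cite{Wid} states that
\begin{equation}\label{SW}
\lim_{n\to\infty}(\det f)^{-n}D_n(f)=E(f),\qquad E(f)=\det T(f)T(f^{-1}).
\end{equation}

The asymptotic theory of $D_n(f)$, for smooth symbols and for the singular symbols of \cite{FH,BT,DIK}, owes much to one scalar example (see \cite{DIK2}):
\[
\varphi_k(z)=\frac{1-k/z}{|1-k/z|},\qquad C_n(k)=D_n(\varphi_k),\qquad k>0.
\]
This determinant is the correlation $\av{\sigma_{00}\sigma_{nn}}$ of the square-lattice Ising model with $k=(\sinh 2\beta J)^{-2}$ \cite{MW}. For $k<1$ it tends to $E(\varphi_k)=(1-k^2)^{1/4}$, which gives the Onsager-Yang magnetization $(1-k^2)^{1/8}$ \cite{Yang}. At $k=1$ the symbol has a Fisher-Hartwig jump. At and near that point,
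\begin{equation}\label{F}
\lim_{n\to\infty}n^{1/4}C_n(e^{-x/n})=F(x),\qquad x\in\R,
\end{equation}
where $F(0)=G(1/2)G(3/2)$, with $G$ the Barnes function \cite{Wu}, and for $x\ne0$
\[
F(x)=(2|x|)^{1/4}\exp\Big[\frac14\int_{|x|}^\infty(\sinh^2\psi-\psi'^2)\,s\,ds\Big]\times
\begin{cases}\cosh\frac12\psi(|x|),&x>0,\\ \sinh\frac12\psi(|x|),&x<0.\end{cases}
\]
Here $\psi(s)\sim\frac2\pi K_0(s)$, $s\to\infty$, solves the Painlev\'e III equation $\psi''+\psi'/s=\frac12\sinh2\psi$ \cite{WMTB,MTW,PT}. The function $F$ is positive and continuous \cite{Tr}. By Griffiths' inequalities $C_n(k)$ decreases with $k$, and $C_n(k)\ge(1-k^2)^{1/4}$ for $k<1$. Therefore the convergence in (\ref{F}) is locally uniform, $F$ is nondecreasing, and $F(x)\ge(2x)^{1/4}$ for $x>0$.

Our purpose is to extend these results from the square lattice to all periodic planar ferromagnets. Let $\G$ be a connected, locally finite graph without loops, embedded in the plane and invariant under translation by $\Z^2$. We assume that $\G/\Z^2$ is finite and that the faces are bounded discs. Let $J_e>0$ be periodic couplings on the edges, and let $\av{\cdot}_\beta$ be the plus state of the Ising model with Hamiltonian $-\sum_{e=uv}J_e\sigma_u\sigma_v$ at inverse temperature $\beta$. The spontaneous magnetization $M_v=\av{\sigma_v}_\beta$ is positive above a critical value $\beta_c\in(0,\infty)$ and zero below it. No symmetry, isoradiality or star-triangle relation is assumed.

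\begin{theorem}\label{alg}
Let $x=(e^{-2\beta J_e})$, where $e$ runs over the edges of $\G/\Z^2$, and let $v$ be a vertex. There is a nonzero polynomial $\mathcal R$ with integer coefficients such that
\[
\mathcal R(x,M_v)=0
\]
for all couplings and all $\beta>\beta_c$. Moreover, at each such point the number $M_v$ is algebraic over the field $\Q(x)$.
\end{theorem}

\begin{remark}
Algebraic formulas for $M_v$ are known for particular families, among them the square lattice \cite{Yang}, the checkerboard and $Z$-invariant models \cite{Bax}, and the 4-8 lattice \cite{BC}. Layered models are studied by means of orthogonal polynomials in \cite{CHM}. We know of no earlier result for a general periodic graph. The proof below does not bound the degree of $\mathcal R$.
\end{remark}

\begin{theorem}\label{crit}
Let $t=\beta-\beta_c$. There are a Euclidean norm $\|\cdot\|$ on $\R^2$, given by (\ref{norm}) below, and constants $A_v>0$ with the following properties. As $t\downarrow0$,
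\begin{equation}\label{mag}
M_v=A_v(2t)^{1/8}(1+O(t)),
\end{equation}
and $t^{-1/8}M_v$ extends to a $C^\infty$ function on an interval $[0,t_0]$. For every primitive vector $a\in\Z^2$, as $n\to\infty$,
\begin{equation}\label{two}
\av{\sigma_v\sigma_{v+na}}_\beta=\frac{A_v^2}{\|na\|^{1/4}}\big(F(t\|na\|)+o(1)\big),
\end{equation}
uniformly for $nt$ in bounded subsets of $\R$. In particular,
\[
\av{\sigma_v\sigma_{v+na}}_{\beta_c}=G(1/2)G(3/2)A_v^2\,\|na\|^{-1/4}(1+o(1)).
\]
\end{theorem}

\begin{remark}
The critical temperature of a periodic planar graph was found by Li \cite{Li} and by Cimasoni and Duminil-Copin \cite{CD}. Chelkak \cite{Ch} proved crossing estimates and conformal invariance of interfaces for these graphs at $\beta_c$. Sharp asymptotics of spin correlations were obtained for the square lattice in the papers cited above and in \cite{CHI}, and for $Z$-invariant weights on isoradial graphs by Chelkak, Izyurov and Mahfouf \cite{CIM}. Theorem \ref{crit} removes the restriction to these weights in the periodic case. Note that the same constant $A_v$ serves for (\ref{mag}) and for every direction in (\ref{two}). We do not claim that (\ref{two}) is uniform in $a$.
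\end{remark}

\begin{remark}
The symbol that arises below is a matrix function. At $\beta_c$ it has a jump with the two exponents $\pm1/2$. They differ by an integer, so this case lies outside the block Fisher-Hartwig theorem of \cite{BEV}. It is a matrix analogue of the situation of Basor and Tracy \cite{BT}, settled for scalar symbols by Deift, Its and Krasovsky \cite{DIK}, and the leading asymptotics have two terms (Lemma \ref{twoterm}). We then show that for a ferromagnet exactly one of them is present. For the scalar transition from a smooth symbol to a singular one, see \cite{CIK}.
\end{remark}

Both theorems rest on a representation of the two-point function as a block Toeplitz determinant whose symbol is an involution. To derive it we use the Kac-Ward matrix. Let $(H,x)$ be one of the two weighted graphs
\[
\text{(I)}\quad H=\G^*,\quad x_e=e^{-2\beta J_e};\qquad\qquad
\text{(II)}\quad H=\G,\quad x_e=\tanh\beta J_e,
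\]
where $\G^*$ is the dual graph. Draw $H$ periodically, with polygonal edges whose corners are rational points, and regard the corners as vertices. Whenever an edge is subdivided, one piece keeps the weight and the others get weight $1$. For oriented edges $e,e'$ put
\[
\Lambda_{ee'}=x_{e'}\exp\big(\tfrac i2\angle(e,e')\big)
\]
if $e'$ begins where $e$ ends and $e'$ is not the reversal $\bar e$ of $e$, and put $\Lambda_{ee'}=0$ otherwise. Here $\angle(e,e')\in(-\pi,\pi)$ is the turning angle. Let $K=I-\Lambda$. Given a basis $a,b$ of $\Z^2$, let $K(z,w)$ be the finite matrix by which $K$ acts on vectors that are multiplied by $z$ and $w$ under translation by $a$ and $b$. Its determinant $P(z,w)$ is not changed by subdividing edges. We quote two sets of facts.

\medskip
(K1) \cite{KW,Lis,CCK} Let $K_0$ be the Kac-Ward matrix of a finite subgraph of $H$. Then $\det K_0=Z^2$ identically in the weights, where $Z$ is the sum of $\prod x_e$ over the even subgraphs. The entries of $K_0^{-1}$ are sums, with phases, over subgraphs with two defects. Consequently
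\[
|(K_0^{-1})_{ee'}|\le C\,Z_{uu'}/Z\le C .
\]
Here $u$ is the end of $e$, $u'$ is the beginning of $e'$, $Z_{uu'}$ is the sum over the subgraphs whose odd vertices are $u,u'$ (with $Z_{uu}=Z$), and $C$ depends only on $\min x_e$. In case (II), $Z_{uu'}/Z$ is a spin correlation with free boundary conditions.

\smallskip
(K2) \cite{CD} The polynomials $P$ in cases (I) and (II) differ by a positive factor, analytic in $\beta$ and independent of $z,w$. One has $P(z,w)=P(1/z,1/w)$. On the torus $|z|=|w|=1$ the function $P$ is positive, except that it vanishes at $z=w=1$ when $\beta=\beta_c$. The curve $P=0$ is a Harnack curve, so this zero is an ordinary isolated double point \cite{KOS,MR}. In case (II), $P(1,1)=(Z_0-Z_1)^2$. Here $Z_0$ is the sum over the even subgraphs of $\G/\Z^2$ whose class in $H_1(\R^2/\Z^2;\Z/2)$ is zero, and $Z_1$ is the sum over the others.

\begin{lemma}\label{node}
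There are a positive definite quadratic form $Q$ and a number $m>0$ such that
\begin{equation}\label{Q}
P(e^{i\theta},e^{i\omega})=Q(\theta,\omega)+m^2t^2+O\big((|\theta|+|\omega|+|t|)^3\big).
\end{equation}
At $t=0$ the kernel of $K(1,1)$ has dimension at least two.
\end{lemma}

\begin{proof}
By (K2), $P$ is even in $(\theta,\omega)$ and its Hessian in these variables is positive definite. For (\ref{Q}) it remains to show that $Z_0-Z_1$ has a simple zero at $\beta_c$. We use the coupling of even subgraphs with the random-cluster model \cite{GJ}. Give a set $S$ of edges of $\G/\Z^2$ a probability proportional to $\prod_{e\in S}x_e\prod_{e\notin S}(1-x_e)$ times the number of even subgraphs of $S$. This is the random-cluster measure with $q=2$ and $p_e=2x_e/(1+x_e)$. Let $\rk S$ be the dimension of the subspace of $H_1(\R^2/\Z^2;\Z/2)$ spanned by the cycles in $S$. Then
\[
\frac{Z_0-Z_1}{Z_0+Z_1}=\mathbb E\big[2^{1-\rk S}-1\big].
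\]
The function in brackets is decreasing and not constant. The $\beta$-derivative of its mean is a positive combination of its covariances with the indicators of the events $e\in S$. The other edges are stochastically larger given $e\in S$ than given $e\notin S$. So these covariances are nonpositive, and they are negative for each edge on which $\rk S$ depends. Hence $m>0$.

Let $d_e\in\C$ be the unit direction of $e$. Since $\angle(\bar e',e)=-\angle(\bar e,e')$ and $\exp(i\angle(\bar e,e'))=-d_{e'}/d_e$, the matrix $(d_ex_eK_{\bar ee'})_{e,e'}$ is antisymmetric. Thus $K(1,1)$ has even rank. It also has even size, and it is singular at $t=0$.
\end{proof}

Identify $Q$ with its symmetric matrix. For a vector $r$, written in the basis $a,b$, define
\begin{equation}\label{norm}
\|r\|=m\,(r^{T}Q^{-1}r)^{1/2}.
\end{equation}
This norm depends neither on the basis nor on the choice between (I) and (II).

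Now fix a vertex $v$ of $\G$ and a primitive vector $a$, and complete $a$ to a basis $a,b$. Take a point $o$ in a face of $H$; in case (I) take it in the face $v$. Choose $o$ so that the lines $o+jb+\R a$, $j\in\Z$, contain no vertex, and subdivide $H$ so that every edge meets at most one of these lines. Let $d$ be the number of oriented edges that cross the segment $[o,o+a]$. Include them among the representatives of the oriented edges modulo $\Z^2$, and take the other representatives in the strip between the lines $j=0$ and $j=1$. Let $\chi_+$ and $\chi_-$ project on the edges that cross the segment into and out of this strip, respectively. Put $\chi=\chi_++\chi_-$ and $\Sigma=\chi_+-\chi_-$. Then $w$ enters only through the crossing edges:
\begin{equation}\label{gauge}
K(z,w)=w^{-\chi_-}\big(w^{-\Sigma}-\Lambda(z,1)\big)w^{\chi_+}.
\end{equation}
On the range of $\chi$, define the $d\times d$ matrices
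\begin{gather*}
\Phi(z,w)=(2\chi K(z,w)^{-1}\chi-I)\Sigma,\\
L(z)=\Phi(z,-1),\qquad f(z)=\frac1{2\pi}\int_0^{2\pi}\Phi(z,e^{i\omega})\,d\omega .
\end{gather*}
By (K2), $L$ has no poles on the unit circle, for any $\beta$. For a matrix $L$ without eigenvalues on the imaginary axis, $\sign L$ denotes the involution equal to $\pm I$ on the spectral subspaces of the half-planes $\pm\Re\mu>0$.

\begin{lemma}\label{rep}
For $|z|=1$ we have $\dim\ker L(z)=\dim\ker K(z,1)$ and
\begin{equation}\label{char}
P(z,e^{i\omega})=P(z,-1)\det\Sigma\,\det\big(i\sin\tfrac\omega2-\cos\tfrac\omega2\,L(z)\big).
\end{equation}
If $\beta\ne\beta_c$, then $f=\sign L$, and for $n\ge1$
\begin{align}
\av{\sigma_v\sigma_{v+na}}_\beta^2&=(\det\Sigma)^nD_n(f)&&\text{in case (I)},\label{toep}\\
|f_n|&\le C\av{\sigma_v\sigma_{v+na}}_\beta&&\text{in case (II)},\label{ferm}
\end{align}
where $C$ is independent of $n$ and locally uniform in $\beta\in(0,\infty)$.
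\end{lemma}

\begin{proof}
Put $Y(w)=\chi(w^{-\Sigma}-\Lambda(z,1))^{-1}\chi$. By (\ref{gauge}), $Y(-1)=-(\Sigma L+I)/2$. The matrix $w^{-\Sigma}-\Lambda(z,1)$ differs from its value at $w=-1$ by $(w^{-\Sigma}+I)\chi$. Consider therefore
\[
X=I+Y(-1)(w^{-\Sigma}+I)=\tfrac12\Sigma\,[(w-1)-(w+1)L]\,w^{-\chi_+}.
\]
Then $\det X=P(z,w)/P(z,-1)$, $\dim\ker X=\dim\ker K(z,w)$, and $Y(w)=X^{-1}Y(-1)$. This proves the first two assertions. Substituting in $\Phi=(2w^{-\chi_+}Y(w)w^{\chi_-}-I)\Sigma$, we find
\[
\Phi(z,w)=[(w-1)-(w+1)L]^{-1}[(w-1)L-(w+1)].
\]
For $\beta\neq\beta_c$, (\ref{char}) and (K2) show that $L$ has no imaginary eigenvalues. If $L$ is replaced by a number $\mu$, the last expression has its pole at $w=(1+\mu)/(1-\mu)$. It equals $1$ at $w=0$ and $-1$ at $w=\infty$. Its mean over $|w|=1$ is thus the sign of $\Re\mu$, and $f=\sign L$.

Let finite subgraphs exhaust $H$. By (K1) the entries of $K_0^{-1}$ stay bounded, and any limit point is a bounded right inverse of $K$. Since $P\ne0$ on the torus, there is only one such inverse, the one with symbol $K(z,w)^{-1}$. So the entries converge to those of this inverse.

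In case (II), (K1) now bounds the entries of $f_n$ by correlations $\av{\sigma_u\sigma_{u'-na}}_\beta$ or $\av{\sigma_u\sigma_{u'+na}}_\beta$, with $u,u'$ in a fixed finite set. Griffiths' inequality gives (\ref{ferm}).

In case (I) the even subgraphs are the domain walls. So the correlation in finite volume, with plus boundary conditions, is $Z'/Z$, where $Z'$ is obtained by changing the signs of the weights that cross $[o,o+na]$. Let $\chi_n$ project on these oriented edges. Then
\[
(Z'/Z)^2=\det(K_0+2\Lambda_0\chi_n)/\det K_0=\det\chi_n(2K_0^{-1}-I)\chi_n,
\]
where $\Lambda_0=I-K_0$ and the last determinant is taken on the range of $\chi_n$. In the limit this matrix becomes $T_n(f\Sigma)$, up to the order of the blocks.
\end{proof}

The plus state is mixing, so the left side of (\ref{toep}) tends to $M_v^4$. As $\det f$ is a constant equal to $\pm1$, (\ref{SW}) gives, in case (I),
\begin{equation}\label{ME}
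M_v^4=E(f)=\det T(f)^2,\qquad\beta>\beta_c .
\end{equation}
Theorem \ref{alg} will follow from a general statement about constants of this kind.

\begin{theorem}\label{const}
Let $\K\subset\C$ be an algebraically closed field. Let $L(z)$ be a square matrix over $\K(z)$ which, for $|z|=1$, has no poles and no eigenvalues on the imaginary axis. Then $E(\sign L)\in\K$.
\end{theorem}

\begin{remark}
For certain algebraic symbols the constant $E$ has been expressed through theta functions; see \cite{IMM}. We use instead the determinant central extension of a loop group, as in \cite{SW}, and the fact that $\sign L$ defines a line bundle of order two on the spectral curve.
\end{remark}

\begin{proof}
Put $f=\sign L$. If $T(f)$ is not invertible, then $E(f)=0$. Assume that it is invertible.

We first construct two square roots of a rational matrix. Let $\mathcal C$ be the smooth compact curve, possibly disconnected, defined over $\K$ by the square-free part of $\det(\mu-L(z))$. The Riesz projection $\mathsf p$ of $L(z)$ at the eigenvalue $\mu$ is a rational matrix function on $\mathcal C$. Over an annulus $1-\epsilon<|z|<1+\epsilon$, the sign $\varepsilon$ of $\Re\mu$ is locally constant on $\mathcal C$. It is the transition function of a line bundle for the covering of $\mathcal C$ by $\{|z|<1+\epsilon\}$ and $\{|z|>1-\epsilon\}$, and the square of this bundle is trivial. Points of order two on the Jacobian of each component are defined over $\K$. So the bundle has a meromorphic section $(s_+,s_-)$, nonzero on each component, with
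\[
s_+=\varepsilon s_-,\qquad s_\pm^2\ \text{the restrictions of one function in }\K(\mathcal C).
\]
Let $S_\pm(z)$ be the sum of $s_\pm\mathsf p$ over the points of $\mathcal C$ above $z$. These matrices and their inverses are meromorphic in $|z|<1+\epsilon$ and in $|z|>1-\epsilon$ (including $\infty$), respectively. Their entries are algebraic over $\K(z)$. On the annulus they commute, and
\begin{equation}\label{S}
S_+=S_-f,\qquad S_+^2=S_-^2=S,
\end{equation}
where $S$ is a matrix over $\K(z)$. Replacing $z$ by $rz$, with $r$ rational and close to $1$, changes neither $D_n(f)$ nor $E(f)$. So we may assume that $S_\pm^{\pm1}$ have no poles on the unit circle. Adjoining a diagonal entry $1$ to $f$ and a suitable entry $z^\nu$ to $S_\pm$, we may also assume that $\det S_\pm$ have winding number zero.

Since $T(f)$ is invertible, there is a Wiener-Hopf factorization $f=f_-f_+$ with $f_-(\infty)=I$, and $T(f)=T(f_-)T(f_+)$ \cite{BS}. By (\ref{S}),
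\[
R=S_-f_-=S_+f_+^{-1}
\]
is rational, and its poles are bounded by those of $S_\pm$. Among rational matrices with such poles it is the only one for which $S_+^{-1}R$ is holomorphic inside the circle and $S_-^{-1}R$ is holomorphic outside, with value $I$ at $\infty$. This follows from Liouville's theorem. Now a function algebraic over $\K(z)$ has its poles in $\K\cup\{\infty\}$, and its Laurent coefficients at points of this set lie in $\K$. So the conditions on $R$ form a finite linear system over $\K$ with a unique solution, and $R$ is a matrix over $\K(z)$.

Next let $\mathcal G$ be the group of invertible operators $T(c)+(\text{trace class})$, where the symbol $c$ and its inverse are analytic on the circle. Let $\mathcal N$ be the normal subgroup of operators with symbol $I$ and determinant in $\K$. Let $\mathcal V$ be the $\K$-space of vectors over $\K(z)$ without poles in $|z|\le1$. It is dense in $H^2$, and the bilinear pairing $\sum_jg_j\cdot g'_j$ maps $\mathcal V\times\mathcal V$ to $\K$.

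Call $c$ \emph{exterior} if it extends meromorphically to $|z|>1$, including $\infty$, and is algebraic over $\K(z)$. In that case $T(c)\mathcal V\subset\mathcal V$, because $T(c)g$ is the sum of the principal parts of $cg$ outside the circle (with its polynomial part at $\infty$). Also $T(c)T(c')-T(cc')$ has finite rank. Hence the operators $q\in\mathcal G$ such that the symbol $c$ is exterior, $q-T(c)$ has finite rank, and $q\mathcal V=\mathcal V$ form a subgroup $\mathcal G_-$. Let $\mathcal G_+$ be the subgroup of their transposes. We need two properties of these groups.

(a) An element $I+X$ of $\mathcal G_\pm$ with symbol $I$ lies in $\mathcal N$. Indeed, for $\mathcal G_-$ the $\K$-space $X\mathcal V$ is invariant under $X$ and spans its range. Vectors of $\mathcal V$ that are independent over $\K$ are independent over $\C$. So $X$ acts on its range by a matrix over $\K$.

(b) Every exterior $c$ with $\det c$ of winding number zero is the symbol of some $q\in\mathcal G_-$. If $c$ is rational, one can take $q\in\mathcal G_-\cap\mathcal G_+$. Indeed, $T(c)$ has index zero, so by density some operator $q=T(c)+\sum_ig_i\otimes g_i'$ with $g_i,g_i'\in\mathcal V$ is invertible. Clearly $q\mathcal V\subset\mathcal V$. The operator $X=T(c^{-1})q-I$ has finite rank and preserves $\mathcal V$. For $g\in\mathcal V$, the vector $q^{-1}g=T(c^{-1})g-Xq^{-1}g$ therefore lies in the complex span of $\mathcal V$. A linear system over $\K$ that is solvable over $\C$ is solvable over $\K$, so $q^{-1}g\in\mathcal V$. If $c$ is rational, the same argument applies to the transpose of $q$.

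By (b) and its transpose, choose $q_\pm\in\mathcal G_\pm$ with symbols $S_\pm$, and $q_R,q_S\in\mathcal G_-\cap\mathcal G_+$ with symbols $R,S$. Note that $T(f_\pm)\in\mathcal G_\pm$. By (a), in the quotient $\mathcal G/\mathcal N$ we have
\[
T(f_-)=q_-^{-1}q_R,\qquad T(f_+)=q_R^{-1}q_+,\qquad q_-^2=q_S=q_+^2 .
\]
The commutator $\gamma=q_-^{-1}q_+q_-q_+^{-1}$ has symbol $I$, so it is central in the quotient. There $q_+=q_-^{-2}q_+q_-^2=\gamma^2q_+$. Thus $(\det\gamma)^2\in\K$, and hence $\gamma\in\mathcal N$. It follows that in the quotient
\[
T(f)^2=(q_-^{-1}q_+)^2=q_-^{-2}q_+^2=1,
\]
which means that $\det T(f)^2\in\K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{alg}]
The edges of $H$ have rational directions, so the phases in $\Lambda$ are algebraic numbers. By (\ref{ME}) and Theorem \ref{const}, $M_v$ is algebraic over $\Q(x)$ at every point $x$ of the ordered region. This region is open by (K2). It is connected, since by Griffiths' inequality it is preserved when any $x_e$ decreases. By (\ref{ME}), $M_v$ is real analytic there. There are countably many nonzero integer polynomials $\mathcal R$, so for one of them $\mathcal R(x,M_v(x))$ vanishes on a set of positive measure. It then vanishes identically.
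\end{proof}

We turn to the critical point. For $t=0$ and $z\ne1$, define $f=\sign L$. Up to a smooth change of basis, the symbol $f$ turns out to be built from $\varphi_k$.

\begin{lemma}\label{normal}
In either case (I) or (II) there are $t_0>0$, a real analytic function $\kappa(t)=\|a\|t+O(t^2)$, a constant diagonal matrix $\Sigma_0$ with entries $\pm1$, and a $C^\infty$ invertible matrix function $U(z,t)$ on $\{|z|=1\}\times[-t_0,t_0]$, such that for $(z,t)\ne(1,0)$
\begin{equation}\label{conj}
f=U\Omega_kU^{-1},\qquad
\Omega_k=\begin{pmatrix}0&\varphi_k\\ \varphi_k^{-1}&0\end{pmatrix}\oplus\Sigma_0,\qquad k=e^{-\kappa(t)}.
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{char}), $L$ has an imaginary eigenvalue only at $(z,t)=(1,0)$. There the eigenvalue is $0$, and it has algebraic multiplicity two by (\ref{Q}). By Lemmas \ref{node} and \ref{rep} its geometric multiplicity is also two. Near $(1,0)$, therefore, $L$ is analytically similar to $(cI+N)\oplus L'$. Here $N$ is a traceless $2\times2$ matrix, $c$ and $N$ vanish at $(1,0)$, and $L'$ has no imaginary eigenvalues. The analytic involution $\sign L'$ is locally analytically similar to a constant $\Sigma_0$.

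Write $N^2=\Delta I$, $z=e^{i\theta}$ and $\tau=\tan(\omega/2)$. By (\ref{char}), $P$ is a nonvanishing analytic multiple of $(\tau+ic)^2+\Delta$. Now $P$ is real and is even in $(\theta,\tau)$. By uniqueness in the Weierstrass preparation theorem, $ic$ and $\Delta$ are real for real $\theta,t$, and $\Delta$ is even in $\theta$. Completing the square in (\ref{Q}), we see that the quadratic part of $\Delta$ is a positive multiple of $\theta^2+\|a\|^2t^2$. Preparation in $\theta$ then gives $\Delta=(\text{unit})\cdot(\theta^2+\kappa(t)^2)$, with $\kappa$ as in the statement. Put
\[
\xi=1-kz,\qquad\eta=1-k/z .
\]
These are local analytic coordinates at $(1,0)$, and $\xi\eta=2k(\cosh\kappa-\cos\theta)$. So $\Delta=\gamma^2\xi\eta$, where $\gamma$ is analytic and is positive for real $\theta,t$. Since $c$ is imaginary,
\[
\sign(cI+N)=N'/|1-kz|,\qquad N'=N/\gamma,\qquad N'^2=\xi\eta I .
\]

Let $\xi N_1+\eta N_2$ be the linear part of $N'$. Then $N_1^2=N_2^2=0$ and $N_1N_2+N_2N_1=I$. Choose a vector $y_0$ with $N_2y_0\ne0$, and put $e_1=N'(0,\eta)y_0/\eta$. The vector $N'e_1$ vanishes at $\xi=0$, so $N'e_1=\xi e_2$ with $e_2$ analytic. It follows that $N'e_2=\eta e_1$. At the origin $N_2e_1=0$ and $N_2e_2=N_2N_1e_1=e_1\ne0$, so $e_1,e_2$ is a basis. In this basis $N'=\left(\begin{smallmatrix}0&\eta\\ \xi&0\end{smallmatrix}\right)$. This gives (\ref{conj}) for small $|\theta|$ and $|t|$, with an analytic matrix $U_0$ in place of $U$.

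On a rectangle $[\epsilon,2\pi-\epsilon]\times[-t_0,t_0]$ in the variables $(\theta,t)$, with $\epsilon$ and $t_0$ small, $f$ and $\Omega_k$ are smooth involutions with the same trace. Their eigenbundles are trivial, so $f=U_1\Sigma_1U_1^{-1}$ and $\Omega_k=U_2\Sigma_1U_2^{-1}$ with $U_1,U_2$ smooth and $\Sigma_1$ constant. Near the two sides $\theta=\epsilon$ and $\theta=2\pi-\epsilon$, the function $U_1^{-1}U_0U_2$ takes values in the centralizer of $\Sigma_1$. This group is a product of two complex general linear groups, and so is connected. Hence the function extends from neighborhoods of these sides to a smooth map $U_3$ of the rectangle into the centralizer. The matrix $U_1U_3U_2^{-1}$ continues $U_0$ around the circle.
\end{proof}

By (\ref{conj}), $f$ is uniformly bounded, so its Fourier coefficients are continuous in $t$. Correlations in the plus state are right-continuous in $\beta$. Therefore (\ref{toep}) holds at $t=0$ as well. In case (II), the symbol at $t=0$ is piecewise smooth with one jump, because $\varphi_1(e^{i\theta})=ie^{-i\theta/2}$ for $0<\theta<2\pi$. Hence $nf_n$ has a nonzero limit. Letting $\beta\uparrow\beta_c$ in (\ref{ferm}) and using monotonicity in $\beta$, we obtain
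\begin{equation}\label{lower}
\liminf_{n\to\infty}\,n\av{\sigma_v\sigma_{v+na}}_{\beta_c}>0 .
\end{equation}

From now on we are in case (I). We compare the determinants of $f$ and $\Omega_k$, in the spirit of the localization theorems for Fisher-Hartwig symbols \cite{BS}. Identify vector functions on the circle with their Fourier coefficients in $\ell^2(\Z)\otimes\C^d$. Let $\Pi$ project on the indices $j\ge0$, let $\Pi^\perp=I-\Pi$, and put
\[
\delta=U^{-1}\Pi U-\Pi=U^{-1}[\Pi,U].
\]
The blocks $\delta_{jl}$ and their $t$-derivatives decay faster than any power of $|j|+|l|$.

For $k\le1$ we have $\Omega_k=b_-b_+$, where
\[
b_+=\begin{pmatrix}\xi^{1/2}&0\\0&\xi^{-1/2}\end{pmatrix}\oplus I,\qquad
b_-=\begin{pmatrix}0&\eta^{1/2}\\ \eta^{-1/2}&0\end{pmatrix}\oplus\Sigma_0 .
\]
For a rapidly decaying vector $g$, define
\begin{equation}\label{B}
h=\Pi b_-^{-1}\Pi g+\Pi^\perp b_+\Pi^\perp g,\qquad y=b_+^{-1}h,\qquad\tilde y=b_-h,\qquad Bg=\tilde y-y .
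\end{equation}
Then
\begin{equation}\label{half}
\Omega_ky=\tilde y,\qquad\Pi^\perp y=\Pi^\perp g,\qquad\Pi\tilde y=\Pi g .
\end{equation}
For $k<1$ the operator $A=\Pi\Omega_k+\Pi^\perp$ is invertible, and (\ref{half}) says that
\[
B=VA^{-1}=V-V\Pi\,T(\Omega_k)^{-1}\Pi V,\qquad V=\Omega_k-I .
\]
Since $\varphi_k(1/z)=\varphi_k(z)^{-1}$, the operator $\Omega_k$ is symmetric for the bilinear pairing $(g,g')=\sum_jg_j\cdot g_j'$. Hence so is $B$. By (\ref{B}), each entry of the block $B_{jl}$ is a sum of at most $2(|l|+1)$ monomials in $k$, with coefficients of modulus at most $1$ and degrees at most $|j|+2|l|$. So $B$ is symmetric for $k=1$ too, and
\[
|\partial_k^pB_{jl}|\le C_p(1+|j|+|l|)^{p+1},\qquad0<k\le1 .
\]
With $W=\diag\big((1+|j|)^\nu\big)$ and $\nu\ge10$, put
\[
\hat\delta=W\delta W,\qquad\hat B=W^{-1}BW^{-1},\qquad\rho(t)=\det(I+\hat\delta\hat B),\qquad0\le t\le t_0 .
\]

\begin{lemma}\label{rho}
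The function $\rho$ is $C^\infty$ on $[0,t_0]$, and for $t>0$
\begin{equation}\label{Mrho}
M_v^4=\rho(t)^2(1-k^2)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
For $t>0$ we have $\rho=\det(I+\delta B)$, which is independent of $\nu$. The operator $\hat\delta$ is a smooth function of $t$ in the trace norm. For any $p$, $\hat B$ is $C^p$ on $[0,t_0]$ in the operator norm once $\nu$ is large. So $\rho$ is smooth. For $t>0$,
\[
U^{-1}(\Pi f+\Pi^\perp)U=A+\delta V=(I+\delta B)A .
\]
The operator $\Pi f+\Pi^\perp$ is block triangular. Its square differs from $I$ by a trace class operator and has determinant $E(f)$. In the same way $\det A^2=E(\Omega_k)=E(\varphi_k)^2=(1-k^2)^{1/2}$. Finally,
\[
\big((I+\delta B)A\big)^2=(I+\delta B)\cdot A(I+\delta B)A^{-1}\cdot A^2 .
\]
Take determinants and use (\ref{ME}).
\end{proof}

So far $\rho(0)$ might be zero. To exclude this, and to prove (\ref{two}), we need the determinants of finite size.

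\begin{lemma}\label{twoterm}
There is a constant $\rho_*$ such that, if $n\to\infty$ and $n\kappa(t)\to x\in\R$, then
\begin{equation}\label{BTform}
n^{1/2}|D_n(f)|\to\big|\rho(0)^2F(x)^2+\rho_*^2F(-x)^2\big| .
\end{equation}
If $\rho(0)=\rho_*=0$, then $D_n(f)=o(n^{-2})$ at $t=0$.
\end{lemma}

\begin{proof}
Since $|\varphi_k|=1$, the singular values $s_1\le\dots\le s_n$ of $T_n(\varphi_k)$ are at most $1$. Their product is $C_n(k)$. Hence, by (\ref{F}),
\[
\|T_n(\Omega_k)^{-1}\|=1/s_1\le1/C_n(k)=O(n^{1/4}).
\]
For $k=1$ the Fourier coefficients of $\varphi_k$ are $1/(\pi(j+\frac12))$, so
\[
\sum_{j=1}^n(1-s_j^2)=\sum_{j\in\Z}\frac{\min(|j|,n)}{\pi^2(j+\frac12)^2}\to\infty .
\]
Thus $s_2\cdots s_n\to0$, and $1/s_1=o(n^{1/4})$ in this case. Put $\epsilon_n=(|\kappa|^{1/2}+n^{-1})/s_1$. We have shown that
\begin{equation}\label{eps}
\epsilon_n=O(n^{-1/4})\quad\text{if $n\kappa$ is bounded},\qquad\epsilon_n=o(n^{-3/4})\quad\text{if }t=0 .
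\end{equation}

Let $\Pi_n=\Pi-z^n\Pi z^{-n}$ be the projection on $0\le j<n$, and let
\[
A_n=I+\Pi_nV,\qquad B_n=VA_n^{-1}=V-V\Pi_nT_n(\Omega_k)^{-1}\Pi_nV .
\]
Then $B_n$ is symmetric, $\|A_n^{-1}\|=O(1/s_1)$, and
\begin{equation}\label{inner}
\Pi_nB_n\Pi_n=I-T_n(\Omega_k)^{-1}.
\end{equation}
As $U^{-1}\Pi_nU=\Pi_n+\delta-z^n\delta z^{-n}$, conjugating $I+\Pi_n(f-I)$ by $U$ gives
\begin{equation}\label{ratio}
D_n(f)=D_n(\Omega_k)\det\big(I+(\delta-z^n\delta z^{-n})B_n\big),\qquad|D_n(\Omega_k)|=C_n(k)^2 .
\end{equation}
So we need $B_n$ near the indices $0$ and $n$. In the rest of the proof $\nu=10$, and $B,h,y,\tilde y$ are taken at $k=1$. All estimates are uniform for $\|Wg\|,\|Wg'\|\le1$.

By (\ref{B}), the coefficients of $h$ are $O((1+|j|)^{-9})$. Let $\lambda(g)$ be the value at $z=1$ of the first component of $h$. The factors $\xi^{-1/2}$ and $\eta^{-1/2}$ in $y$ and $\tilde y$ multiply only this component. Suppose that $\lambda(g)=0$. Then this component can be divided by $1-z$, and so the coefficients of $y$ and $\tilde y$ are $O((1+|j|)^{-3/2})$. In particular $y$ and $\tilde y$ are bounded functions. By (\ref{half}),
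\[
A_ny-g=\Pi_n(\Omega_k-\Omega_1)y+z^n\Pi z^{-n}(y-g).
\]
Since $|\varphi_k-\varphi_1|\le C\min(1,|\kappa/\theta|)$ for $|\theta|\le\pi$, the right side has norm $O(|\kappa|^{1/2}+n^{-1})$. Thus $A_n^{-1}g=y+O(\epsilon_n)$. In the same way, using $\Omega_1\tilde y=y$, we get $A_n^{-1}z^ng=z^n\tilde y+O(\epsilon_n)$. Applying $V$, we obtain in $\ell^2$
\begin{equation}\label{good}
B_ng=Bg+O(\epsilon_n),\qquad B_nz^ng=-z^nBg+O(\epsilon_n),\qquad\text{if }\lambda(g)=0 .
\end{equation}

Let $g_0$ be the second coordinate vector at the index $0$, and let $g_1$ be the first coordinate vector at the index $-1$. From (\ref{B}),
\[
\lambda(g_0)=\lambda(g_1)=1,\qquad(g_0,Bg_0)=1,\qquad(g_1,Bg_1)=-1 .
\]
The nontrivial part of $T_n(\Omega_k)^{-1}$ is off-diagonal, with $T_n(\varphi_k)^{-1}$ in the lower left corner. So (\ref{inner}) gives
\[
(g_0,B_ng_0)=(z^ng_1,B_nz^ng_1)=1,\qquad(g_0,B_nz^ng_1)=-r_n,
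\]
where $r_n=(T_n(\varphi_k)^{-1})_{0,n-1}$. By Cramer's rule and the identity $-z\varphi_k(z)=\varphi_{1/k}(1/z)$,
\[
r_n=\frac{D_{n-1}(-z\varphi_k)}{D_n(\varphi_k)}=\frac{C_{n-1}(1/k)}{C_n(k)}\to\frac{F(-x)}{F(x)} .
\]
Any $g$ is the sum of $\lambda(g)g_0$, or of $\lambda(g)g_1$, and a vector in the kernel of $\lambda$. Hence (\ref{good}), the decay of $y$ and $\tilde y$, and the symmetry of $B_n$ and $B$ give, for all $g,g'$,
\begin{align*}
(g,B_ng')&=(g,Bg')+O(\epsilon_n),\\
(z^ng,B_nz^ng')&=-(g,Bg')+O(\epsilon_n),\\
(g,B_nz^ng')&=-r_n\lambda(g)\lambda(g')+O(\epsilon_n).
\end{align*}

Let $\hat\lambda$ be the rank one operator of the bilinear form $\lambda(W^{-1}\cdot)\lambda(W^{-1}\cdot)$. Substitute $\delta=W^{-1}\hat\delta W^{-1}$ in (\ref{ratio}) and permute the factors cyclically. The last determinant in (\ref{ratio}) becomes that of
\begin{equation}\label{block}
\begin{pmatrix}I+\hat\delta\hat B&-r_n\hat\delta\hat\lambda\\ r_n\hat\delta\hat\lambda&I+\hat\delta\hat B\end{pmatrix}+O(\epsilon_n).
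\end{equation}
Here $\hat\delta$ and $\hat B$ are taken at $t=0$, and the error is in the trace norm. The displayed matrix is similar to the direct sum of the two operators $I+\hat\delta(\hat B\pm ir_n\hat\lambda)$. Since $\hat\lambda$ has rank one,
\[
\det\big(I+\hat\delta(\hat B+s\hat\lambda)\big)=\rho(0)+s\rho_*
\]
for some constant $\rho_*$. So the determinant of (\ref{block}) is $\rho(0)^2+r_n^2\rho_*^2+O(\epsilon_n)$. With (\ref{ratio}) and (\ref{F}), this proves (\ref{BTform}).

If $\rho(0)=\rho_*=0$, both summands have a kernel. Then two singular values of (\ref{block}) are $O(\epsilon_n)$, while the product of the others is bounded. At $t=0$ we get $D_n(f)=O(n^{-1/2}\epsilon_n^2)=o(n^{-2})$ by (\ref{eps}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{crit}]
By (\ref{toep}) and (\ref{BTform}), if $nt\|a\|\to x$, then
\[
n^{1/2}\av{\sigma_v\sigma_{v+na}}_\beta^2\to\big|\rho(0)^2F(x)^2+\rho_*^2F(-x)^2\big| .
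\]
Correlations increase with $\beta$, so the right side stays bounded as $x\to-\infty$. But for $x<0$ we have $F(x)\le F(0)$ and $F(-x)\ge(2|x|)^{1/4}$. Hence $\rho_*=0$.

If also $\rho(0)=0$, Lemma \ref{twoterm} gives $\av{\sigma_v\sigma_{v+na}}_{\beta_c}=o(1/n)$, which contradicts (\ref{lower}). So $\rho(0)\ne0$.

The function $(1-k^2)/t$ is analytic and equals $2\|a\|$ at $t=0$. Lemma \ref{rho} therefore gives (\ref{mag}) and the smoothness of $t^{-1/8}M_v$, with
\[
A_v=|\rho(0)|^{1/2}\|a\|^{1/8}.
\]
As $A_v$ is determined by (\ref{mag}), it does not depend on $a$. Finally, whenever $nt\|a\|\to x$,
\[
n^{1/4}\av{\sigma_v\sigma_{v+na}}_\beta\to|\rho(0)|F(x)=A_v^2\|a\|^{-1/4}F(x).
\]
Since $F$ is continuous, this is (\ref{two}), with the stated uniformity.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BEV} E. Basor, T. Ehrhardt, J. A. Virtanen, Asymptotics of block Toeplitz determinants with piecewise continuous symbols, Comm. Pure Appl. Math. 78 (2025).

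\bibitem{BT} E. L. Basor, C. A. Tracy, The Fisher-Hartwig conjecture and generalizations, Physica A 177 (1991), 167--173.

\bibitem{Bax} R. J. Baxter, Free-fermion, checkerboard and $Z$-invariant lattice models in statistical mechanics, Proc. Roy. Soc. London A 404 (1986), 1--33.

\bibitem{BC} R. J. Baxter, T. C. Choy, Spontaneous magnetisation of the Ising model on a 4-8 lattice, J. Phys. A 21 (1988).

\bibitem{BS} A. B\"ottcher, B. Silbermann, Analysis of Toeplitz operators, 2nd ed., Springer, 2006.

\bibitem{Ch} D. Chelkak, Ising model and s-embeddings of planar graphs, Ann. Sci. \'Ec. Norm. Sup\'er. 57 (2024).

\bibitem{CCK} D. Chelkak, D. Cimasoni, A. Kassel, Revisiting the combinatorics of the 2D Ising model, Ann. Inst. Henri Poincar\'e D 4 (2017), 309--385.

\bibitem{CHI} D. Chelkak, C. Hongler, K. Izyurov, Conformal invariance of spin correlations in the planar Ising model, Ann. of Math. 181 (2015), 1087--1138.

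\bibitem{CHM} D. Chelkak, C. Hongler, R. Mahfouf, Magnetization in the zig-zag layered Ising model and orthogonal polynomials, Ann. Inst. Fourier 74 (2024).

\bibitem{CIM} D. Chelkak, K. Izyurov, R. Mahfouf, Universality of spin correlations in the Ising model on isoradial graphs, Ann. Probab. 51 (2023), 840--898.

\bibitem{CD} D. Cimasoni, H. Duminil-Copin, The critical temperature for the Ising model on planar doubly periodic graphs, Electron. J. Probab. 18 (2013), no. 44.

\bibitem{CIK} T. Claeys, A. Its, I. Krasovsky, Emergence of a singularity for Toeplitz determinants and Painlev\'e V, Duke Math. J. 160 (2011), 207--262.

\bibitem{DIK} P. Deift, A. Its, I. Krasovsky, Asymptotics of Toeplitz, Hankel, and Toeplitz+Hankel determinants with Fisher-Hartwig singularities, Ann. of Math. 174 (2011), 1243--1299; announced in arXiv:0809.2420.

\bibitem{DIK2} P. Deift, A. Its, I. Krasovsky, Toeplitz matrices and Toeplitz determinants under the impetus of the Ising model: some history and some recent results, Comm. Pure Appl. Math. 66 (2013), 1360--1438.

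\bibitem{FH} M. E. Fisher, R. E. Hartwig, Toeplitz determinants: some applications, theorems, and conjectures, Adv. Chem. Phys. 15 (1968), 333--353.

\bibitem{GJ} G. Grimmett, S. Janson, Random even graphs, Electron. J. Combin. 16 (2009), R46.

\bibitem{IMM} A. R. Its, F. Mezzadri, M. Y. Mo, Entanglement entropy in quantum spin chains with finite range interaction, Comm. Math. Phys. 284 (2008), 117--185.

\bibitem{KW} M. Kac, J. C. Ward, A combinatorial solution of the two-dimensional Ising model, Phys. Rev. 88 (1952), 1332--1337.

\bibitem{KOS} R. Kenyon, A. Okounkov, S. Sheffield, Dimers and amoebae, Ann. of Math. 163 (2006), 1019--1056.

\bibitem{Li} Z. Li, Critical temperature of periodic Ising models, Comm. Math. Phys. 315 (2012), 337--381.

\bibitem{Lis} M. Lis, The fermionic observable in the Ising model and the inverse Kac-Ward operator, Ann. Henri Poincar\'e 15 (2014), 1945--1965.

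\bibitem{MTW} B. M. McCoy, C. A. Tracy, T. T. Wu, Painlev\'e functions of the third kind, J. Math. Phys. 18 (1977), 1058--1092.

\bibitem{MW} B. M. McCoy, T. T. Wu, The two-dimensional Ising model, Harvard University Press, 1973.

\bibitem{MR} G. Mikhalkin, H. Rullg\aa rd, Amoebas of maximal area, Int. Math. Res. Not. 2001, 441--451.

\bibitem{PT} J. Palmer, C. Tracy, Two-dimensional Ising correlations: convergence of the scaling limit, Adv. Appl. Math. 2 (1981), 329--388.

\bibitem{SW} G. Segal, G. Wilson, Loop groups and equations of KdV type, Publ. Math. IH\'ES 61 (1985), 5--65.

\bibitem{Tr} C. A. Tracy, Asymptotics of a $\tau$-function arising in the two-dimensional Ising model, Comm. Math. Phys. 142 (1991), 297--311.

\bibitem{Wid} H. Widom, Asymptotic behavior of block Toeplitz matrices and determinants. II, Adv. Math. 21 (1976), 1--29.

\bibitem{Wu} T. T. Wu, Theory of Toeplitz determinants and the spin correlations of the two-dimensional Ising model. I, Phys. Rev. 149 (1966), 380--401.

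\bibitem{WMTB} T. T. Wu, B. M. McCoy, C. A. Tracy, E. Barouch, Spin-spin correlation functions for the two-dimensional Ising model: exact theory in the scaling region, Phys. Rev. B 13 (1976), 316--374.

\bibitem{Yang} C. N. Yang, The spontaneous magnetization of a two-dimensional Ising model, Phys. Rev. 85 (1952), 808--816.

\end{thebibliography}
\end{document}
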